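\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\HG}{H_{\mathrm G}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
\newcommand{\ol}{\overline}

\begin{document}

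\title{Polylogarithmic Complexes Two Degrees Below Milnor $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Symbols for motivic cohomology}

The motivic cohomology group $H^i(F,\Q(n))$ of a field $F$ is the Adams eigenspace $K^{(n)}_{2n-i}(F)$. It vanishes for $i>n$, and for $i=n$ it is the rational Milnor group $K_n^M(F)$. Goncharov \cite{G95} conjectured that the groups with $i<n$ also have a description by symbols, as the cohomology of his polylogarithmic complexes.

In degree $i=n-1$, the case $n=2$ is a theorem of Suslin \cite{Su}. Rudenko \cite{Ru} proved that the polylogarithmic cohomology in this degree is homotopy invariant for all $n$, and deduced the strong Suslin reciprocity law. Building on this, Bolbachan \cite{Bol} proved the conjecture in degree $n-1$ for fields of characteristic zero.

Less is known in degree $i=n-2$. Kupers, Rudenko and Sierra \cite{KRS1} showed that for $n=3$ the polylogarithmic complex computes $K_5^{(3)}(F)$ modulo $K_4^{(2)}(F)\cdot F^\times$. For $n=4$, Goncharov and Rudenko \cite{GR} constructed a map from $K$-theory to the polylogarithmic cohomology. For number fields, \cite{KRS2} describes all degrees in terms of multiple polylogarithms.

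This paper treats the degrees $n-1$ and $n-2$ in every weight and every characteristic. As a consequence, the main theorem of \cite{Ru} and the strong reciprocity law are extended to the next degree.

\subsection{Main definitions and results}

All fields are infinite, apart from prime fields used as a base, and all abelian groups are tensored with $\Q$.

For $m=2,3$ let $B_m(F)$ be the space generated by symbols $\{x\}_m$, $x\in\mathbb P^1(F)$, with $\{0\}_m=\{\infty\}_m=0$. In $B_2(F)$ one imposes $\{1\}_2=0$ and the five-term relation. In $B_3(F)$ one imposes
\begin{equation}\label{three}
\{x\}_3=\{x^{-1}\}_3,\qquad \{x\}_3+\{1-x\}_3+\{1-x^{-1}\}_3=\{1\}_3
\end{equation}
and Goncharov's $22$-term relation; see \cite{G95} or \cite[\S1.2]{GR}. We study the complex
\[
\cB_3(F,n):\qquad [B_3(F)\otimes\Lambda^{n-3}F^\times]_t\stackrel{\delta}{\lra} B_2(F)\otimes\Lambda^{n-2}F^\times\stackrel{\delta}{\lra}\Lambda^nF^\times,
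\]
placed in degrees $n-2,n-1,n$. The subscript $t$ means that we divide by the elements $\{x\}_3\otimes x\wedge w$, which are the boundaries coming from the tetralogarithm. The differential is
\[
\delta(\{x\}_3\otimes w)=\{x\}_2\otimes x\wedge w,\qquad \delta(\{x\}_2\otimes w)=x\wedge(1-x)\wedge w.
\]
We write $\HG^i(F,\Q(n))$ for the cohomology. For $i=n-1$ this is the group studied in \cite{Ru}.

\begin{conjecture}[Goncharov]\label{conj}
For $n\geq2$ and $i\geq n-2$ one has $H^i(F,\Q(n))\cong\HG^i(F,\Q(n))$.
\end{conjecture}

For $n=2$ and $i=0$ this says that the group
\[
I(F):=H^0(F,\Q(2))=K_4^{(2)}(F)
\]
is zero, which is the first open case of the Beilinson--Soul\'e vanishing conjecture.

Let $v$ be a discrete valuation of a field $E$, trivial on some infinite subfield, with uniformizer $\pi$ and residue field $\kappa$. The residue $\partial_v\colon\Lambda^rE^\times\to\Lambda^{r-1}\kappa^\times$ kills wedges of units and sends $u_1\wedge\dots\wedge u_{r-1}\wedge\pi$ to $\bar u_1\wedge\dots\wedge\bar u_{r-1}$. It extends to a map $\cB_3(E,n)\to\cB_3(\kappa,n-1)$ of degree $-1$ by the rule $\partial_v(\{x\}_m\otimes w)=\{\bar x\}_m\otimes\partial_vw$. Our main theorem is the following.

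\begin{theorem}\label{main}
Let $F$ be a field of any characteristic and let $n\geq2$. For $i\geq n-2$ there are maps $\rho\colon H^i(F,\Q(n))\to\HG^i(F,\Q(n))$, natural in $F$ and compatible with residues, with the following properties.
\begin{enumerate}
\item[(a)] For $i\geq n-1$ the map $\rho$ is an isomorphism.
\item[(b)] The following sequence, whose first map is the product, is exact:
\[
I(F)\otimes K^M_{n-2}(F)\lra H^{n-2}(F,\Q(n))\stackrel{\rho}{\lra}\HG^{n-2}(F,\Q(n))\lra0.
\]
\end{enumerate}
\end{theorem}

Part (a) proves Conjecture 1.1 of \cite{Ru}, and is new in positive characteristic for $n\geq4$. Part (b) is new in every characteristic for $n\geq4$. Its first new case describes $K_6^{(4)}(F)$.

We do not prove that $I(F)=0$. Part (b) shows that this is the only obstruction: \emph{Conjecture \ref{conj} holds for $F$ in all weights if and only if it holds for $F$ in weight two.} By the theorems of Borel and Harder, $I$ vanishes for fields algebraic over a global field, and $I(k(t))=I(k)$ for every $k$. So Conjecture \ref{conj} holds for all purely transcendental extensions of such fields.

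The next statement is the analogue in degree $n-2$ of the main theorem of \cite{Ru}. For $n=3$, the link between homotopy invariance and the group $I$ appears in \cite{KRS1}.

\begin{corollary}\label{homotopy}
For every field $k$ and every $n\geq3$ the complex
\[
0\lra\HG^{n-2}(k,\Q(n))\lra\HG^{n-2}(k(t),\Q(n))\stackrel{\oplus\partial_P}{\lra}\bigoplus_{P\in\mathbb A^1_k}\HG^{n-3}(k_P,\Q(n-1))\lra0
\]
is exact at both ends, and its middle cohomology is
\begin{equation}\label{defect}
\bigoplus_{P\in\mathbb A^1_k}\frac{I(k_P)\cdot K^M_{n-3}(k_P)}{I(k)\cdot K^M_{n-3}(k_P)},
\end{equation}
where the products are taken in $H^{n-3}(k_P,\Q(n-1))$. In particular, the complex is exact if $k$ is algebraically closed or is algebraic over a global field.
\end{corollary}

The reciprocity law conjectured in \cite[\S6]{G05} extends with no vanishing hypothesis. For $n=4$ the target below is the whole trilogarithmic complex.

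\begin{corollary}[Strong reciprocity law]\label{recip}
Let $X$ be a smooth projective curve over an algebraically closed field $k$, and let $n\geq3$. Then the map
\[
\sum_{P\in X}\partial_P\colon\cB_3(k(X),n)\lra\cB_3(k,n-1)
\]
is null-homotopic.
\end{corollary}

The method also gives information in lower degrees. The motivic cohomology of $F$ is the cohomology of a commutative differential graded algebra $\cN(F)$. The Beilinson--Soul\'e conjecture says that its minimal model has no generators of degree $\leq0$. The $K(\pi,1)$-conjecture (see \cite{BK}) says that there are none of degree $\geq2$ either.

\begin{theorem}\label{generators}
Let $F$ be any field. If the minimal model of $\cN(F)$ has a generator of weight $n$ and degree $i\geq2$, then $i\leq n/2-1$ and $i\leq n-6$.
\end{theorem}

Hence the Beilinson--Soul\'e conjecture for $F$ implies the $K(\pi,1)$-conjecture for $F$ in weights $n\leq7$. It also implies that the $1$-minimal model computes $H^i(F,\Q(n))$ for $i\geq n-4$ in every weight.

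\subsection{The structure of the article}

Section \ref{S2} collects the results that we quote. In Section \ref{S3} we deduce all the statements above from Lemmas \ref{LA}, \ref{LB} and \ref{LC}, which are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}.

The main step is Lemma \ref{LA}. As in \cite{KRS1}, we use the rank filtration on $K$-theory and the connectivity theorem of \cite{GKRW}. We do not compute the resulting spectral sequence. Instead we map $K$-theory to the derived indecomposables of $\cN$ in weight $n$. This map vanishes on the part of rank less than $n$, because the motivic cohomology of $\GL_m$ is freely generated in weights at most $m$. The vanishing persists after the units are divided out, so it controls relations between symbols as well as generators.

\subsection{Notations and conventions}

Tensor products of complexes are derived, and commutative algebras in complexes are $E_\infty$-algebras. We write $\pi_d$ for the homology of a complex and $C_*$ for rational chains. An element of weight $n$ and homological degree $d$ is said to have \emph{degree} $i=2n-d$ and \emph{codegree} $n-i$. The sign of $\delta\{x\}_2$ and the position of $\pi$ in the residue differ from \cite{Ru}, which does not affect the cohomology. Finite fields are left out because their rational motivic cohomology vanishes in positive weights.

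\section{Results on motivic cohomology and correlators}\label{S2}

\subsection{The motivic algebra}

For an augmented commutative algebra $A$, let $QA$ be its complex of derived indecomposables. Suppose that $A=\bigoplus_{n\geq0}A_n$ is graded by weight and $A_0=\Q$. By induction on the weight one constructs a \emph{minimal model}: a quasi-isomorphism $(\Sym V,d)\to A$, with $V$ in positive weights and $dV\subset\Sym^{\geq2}V$. Then $V=\pi_*QA$. The quadratic part of $d$ is a cobracket on $V$, and maps of augmented algebras preserve it.

For a connected regular scheme $X$ put
\[
\cN(X)=\bigoplus_{n\geq0}\cN_n(X),\qquad\cN_n(X)=R\Gamma(X,\Q(n))[2n].
\]
We use three standard facts.
\begin{enumerate}
\item[(M1)] The Chern character is a natural equivalence of commutative algebras $K(X)\simeq\cN(X)$, where $K$ is rational $K$-theory \cite[\S14.2]{CD}.
\item[(M2)] Rational motives satisfy localization and absolute purity \cite[\S\S14.2, 14.4]{CD}.
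\item[(M3)] The motivic cohomology of $\GL_m$ is an exterior algebra, over that of the base field, on classes of weights $1,\dots,m$. The K\"unneth formula holds for products of these groups. See \cite{Pu}.
\end{enumerate}

\subsection{Results of Kupers, Rudenko and Sierra}

For a commutative ring $A$, direct sum makes $\bR(A)=\bigoplus_{n\geq0}C_*(B\GL_n(A))$ a commutative algebra graded by $n$. Put $\bG_n=(Q\bR)_n$, and let $\sigma\in\pi_0\bG_1$ be the class of a point. Galatius, Kupers and Randal-Williams \cite{GKRW} proved that for a field $F$
\begin{equation}\label{conn}
\pi_d\bG_n(F)=0\qquad\text{if $n\geq2$ and $d\leq2n-2$.}
\end{equation}
Once the terms containing $\sigma$ are dropped from the cobracket, the spaces $\cG_n(F)=\pi_{2n-1}\bG_n(F)$ form a Lie coalgebra $\cG(F)$.

\begin{theorem}[{\cite[Theorems C.a--C.c and \S1.2]{KRS1}}]\label{KRS}
There are natural elements $\Cor(x_0,\dots,x_n)\in\cG_n(F)$, $x_i\in F$, called correlators, with the following properties. We put $\Cor(x,\dots,x)=0$.
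\begin{enumerate}
\item[(a)] The correlators with distinct arguments span $\cG_n(F)$.
\item[(b)] Correlators are invariant under translations and cyclic permutations of the arguments. They satisfy the shuffle relations: $\Cor(x_0,\omega)=0$ if $\omega$ is the shuffle product of two nonempty words. They also satisfy the decomposition relations
\begin{equation}\label{dec}
\Cor(x_0,\dots,x_n)-\Cor(y_0,\dots,y_n)=\sum\pm\Cor\Bigl(0,\frac{x_{i_1}-x_{j_1}}{y_{i_1}-y_{j_1}},\dots,\frac{x_{i_n}-x_{j_n}}{y_{i_n}-y_{j_n}}\Bigr).
\end{equation}
The signed sum runs over a fixed set of trees on $\{0,\dots,n\}$ with ordered edges $(i_r,j_r)$, and terms with a zero denominator are omitted.
\item[(c)] For distinct arguments, the cobracket of $\Cor(x_0,\dots,x_n)$ equals
\begin{equation}\label{cob}
D(x_0,\dots,x_n):=\sum_{j\in\mathbb Z/(n+1)}\ \sum_{i=1}^{n-1}\Cor(x_j,\dots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n}).
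\end{equation}
\item[(d)] The rules $a\mapsto\Cor(0,a)$, $\{a\}_2\mapsto-\Cor(1,0,a)$ and $\{a\}_3\mapsto-\Cor(1,0,0,a)$ identify $F^\times$, $B_2(F)$ and $B_3(F)$ with $\cG_1(F)$, $\cG_2(F)$ and $\cG_3(F)$. They identify $\delta$ with the cobracket.
\item[(e)] The involution induced by duality of vector spaces acts on $\cG_n(F)$ by $(-1)^n$.
\end{enumerate}
\end{theorem}

We use \eqref{cob} as the definition of $D$ for all tuples. Taking $x=\lambda y$ in \eqref{dec} shows that correlators of weight $\geq2$ are invariant under affine maps, since $\Cor(0,\lambda,\dots,\lambda)=0$ by a shuffle relation. The shuffle relations then give, for $a,b\neq0$,
\begin{equation}\label{rep}
\begin{gathered}
\Cor(0,0,a)=0,\qquad\Cor(0,0,0,a)=0,\\
\Cor(0,0,a,b)=-\{a/b\}_3,\qquad\Cor(0,a,0,b)=2\{a/b\}_3.
\end{gathered}
\end{equation}

\subsection{Results of Gangl, Goncharov and Rudenko}

For $x,y\in F\setminus\{0,1\}$ put
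\begin{align*}
\{x,y\}_{2,1}&=\{1-x^{-1}\}_3+\{1-y^{-1}\}_3+\Bigl\{\frac yx\Bigr\}_3+\Bigl\{\frac{1-y}{1-x}\Bigr\}_3-\Bigl\{\frac{1-y^{-1}}{1-x^{-1}}\Bigr\}_3-\{1\}_3,\\
\gamma(x,y)&=\{x,y\}_{2,1}\otimes\frac xy+\Bigl\{\frac xy\Bigr\}_3\otimes\frac{1-x}{1-y}+\{x\}_3\otimes(1-y^{-1})\\
&\qquad-\{y\}_3\otimes(1-x^{-1})+\{x\}_2\wedge\{y\}_2.
\end{align*}
Let $U_0\subset B_3(F)\otimes F^\times$ be the span of the elements $\{y\}_3\otimes y$. Let $U\subset(B_3(F)\otimes F^\times)\oplus\Lambda^2B_2(F)$ be the span of $U_0$ and all the $\gamma(x,y)$.

\begin{theorem}[{\cite[Theorem 1.14]{GR}, after \cite{Ga}}]\label{Gangl}
One has $U\cap(B_3(F)\otimes F^\times)=U_0$.
\end{theorem}

In the language of \cite{GR}, the elements $\{y\}_3\otimes y$ and $\gamma(x,y)$ are the cobrackets of generators $\{y\}_4$ and $\{x,y\}_{3,1}$ of a space $\mathbb L_4(F)$. The cited theorem says that the kernel of $\mathbb L_4(F)\to\Lambda^2B_2(F)$ is spanned by the $\{y\}_4$.

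\section{The plan of the proof of Theorem \ref{main}}\label{S3}

\subsection{Reduction modulo units}

Let $M=(\Sym V,d)$ be a minimal model of $\cN(F)$, and let $V^{n,i}$ be the space of generators of weight $n$ and degree $i$. In weight one there is only $V^{1,1}=F^\times$. We need two quotients of $M$.

Let $J$ be the ideal generated by the generators of degree $\leq0$. It contains every decomposable element of degree $\leq1$, so it is stable under $d$. The differential of $M/J$ makes
\[
\cL(F)=\bigoplus_n\cL_n(F),\qquad\cL_n(F)=V^{n,1},
\]
a Lie coalgebra, whose cobracket we denote by $\delta$. Its Chevalley--Eilenberg complex $\Lambda^\bullet\cL(F)$ is a subalgebra of $M/J$. A weight-preserving map of minimal models preserves $J$, and on $\Lambda^\bullet\cL$ it is the exterior power of a map of Lie coalgebras.

The second quotient is $\ol M=M/(V^{1,1})$. The decomposable elements form a subcomplex $\ol M^{\rm dec}$. For $n\geq2$ we obtain an exact sequence
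\begin{equation}\label{les}
H^i(\ol M_n)\stackrel{p}{\lra}V^{n,i}\stackrel{d}{\lra}H^{i+1}(\ol M^{\rm dec}_n).
\end{equation}

\subsection{Specialization map}\label{spec}

Let $E,v,\pi,\kappa$ be as in the introduction, with valuation ring $\mathcal O$. Let $j$ and $\iota$ be the inclusions of the generic and the closed point of $\operatorname{Spec}\mathcal O$. There is a map of algebras
\[
\cN(E)\lra\cN_v:=\bigoplus_{n\geq0}R\Gamma(\kappa,\iota^*j_*\Q(n))[2n],
\]
whose restriction to $\cN(\mathcal O)$ factors through $\cN(\kappa)$. By (M2) there is a triangle $\Q\to\iota^*j_*\Q\to\Q(-1)[-1]$, and the class of $\pi$ splits it. Thus $\cN_v\simeq\cN(\kappa)\otimes\Lambda^\bullet(\Q\pi)$, and the motivic residue is the coefficient of $\pi$. Passing to minimal models, we get a map of Lie coalgebras
\[
s_v\colon\cL(E)\lra\cL(\kappa)\oplus\Q\pi.
\]
In weight one it sends $u\pi^r$ to $\bar u+r\pi$. In weights $\geq2$ the map $Q\cN(\kappa)\to Q\cN_v$ is an equivalence. So in these weights $s_v$ does not depend on $\pi$, and it has the following properties.
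\begin{enumerate}
\item[(S1)] It commutes with extensions of discretely valued fields, ramified or not.
\item[(S2)] On elements coming from a subfield $E'\subset\mathcal O$, it is induced by the embedding $E'\to\kappa$.
\end{enumerate}

\subsection{Three lemmas}

\begin{lemma}\label{LA}
There is a natural map of graded Lie coalgebras $e\colon\cG(F)\to\cL(F)$ with the following properties.
\begin{enumerate}
\item[(a)] The map $p$ in \eqref{les} is zero for $i\geq2$. For $i=1$ its image lies in $e(\cG_n(F))$.
\item[(b)] The map $e$ is the identity of $F^\times$ in weight $1$, and is an isomorphism in weights $2$ and $3$.
\end{enumerate}
\end{lemma}

We use $e$ to identify $\cL_2(F)$ with $B_2=B_2(F)$ and $\cL_3(F)$ with $B_3=B_3(F)$.

\begin{lemma}\label{LB}
For $m=2,3$ and $x\in E$ one has $s_v\{x\}_m=\{\bar x\}_m$.
\end{lemma}

\begin{lemma}\label{LC}
The components $\cL_4(F)\to\Lambda^2B_2$ and $\cL_5(F)\to B_2\otimes B_3$ of the cobracket are surjective. If $P_4$ is the kernel of the first one, then $\delta(P_4)=U_0$.
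\end{lemma}

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorem \ref{generators}]
We first show by induction on $n$, using only Lemma \ref{LA}(a), that
\begin{equation}\label{slope}
\ol M_n\text{ is concentrated in degrees}\leq n/2.
\end{equation}
This holds for $\ol M_n^{\rm dec}$ by the induction hypothesis, and it is clear for generators of degree $\leq1$. For $i\geq2$ the space $V^{n,i}$ embeds in $H^{i+1}(\ol M_n^{\rm dec})$, so it vanishes unless $i+1\leq n/2$. This proves \eqref{slope} and the first inequality.

Next let $i\geq2$ and $n-i\leq5$. We show that $V^{n,i}=0$, again by induction on $n$. A monomial in $\ol M_n^{\rm dec}$ of degree $i+1$ has degree $\geq3$ and codegree $\leq4$. Its factors have positive codegree by \eqref{slope}, so each has codegree $\leq4$, and hence degree $\leq1$ by induction. At least three factors therefore have degree one. No factor has degree $\leq0$, since such a factor has codegree $\geq2$. So the monomial lies in
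\[
\Lambda^3B_2,\qquad\Lambda^2B_2\otimes B_3\qquad\text{or}\qquad\Lambda^4B_2.
\]
In $\ol M$ the elements of $B_2$ and $B_3$ are cocycles, and $d\cL_4=\Lambda^2B_2$ by Lemma \ref{LC}. Thus the monomial is the differential of a decomposable element. We conclude that $H^{i+1}(\ol M_n^{\rm dec})=0$, and so $V^{n,i}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $C=M/J$. The ideal $J$ lies in codegrees $\geq2$. Its part of weight $n$ and codegree $2$ is $V^{2,0}\otimes\Lambda^{n-2}F^\times$. We have $V^{2,0}=I(F)$, because the decomposable elements of $M_2$ have degree $2$. The long exact sequence shows that $H^i(M_n)=H^i(C_n)$ for $i\geq n-1$, and that
\[
I(F)\otimes\Lambda^{n-2}F^\times\lra H^{n-2}(M_n)\lra H^{n-2}(C_n)\lra0
\]
is exact. The first map is the product, so it factors through $I(F)\otimes K^M_{n-2}(F)$.

By Theorem \ref{generators}, $C$ equals $\Lambda^\bullet\cL(F)$ in codegrees $\leq5$. Consider the subcomplex
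\[
C'=(\Q\oplus B_2\oplus B_3\oplus P_4)\otimes\Lambda^\bullet F^\times\subset C.
\]
Since $\delta(P_4)=U_0$, we have $H^i(C'_n)=\HG^i(F,\Q(n))$ for $i\geq n-2$.

Filter $C/C'$ by the number of factors from $F^\times$. This filtration is finite in each weight. The associated graded complex is $W\otimes\Lambda^\bullet F^\times$, where $W$ is the quotient of $C/(F^\times)$ by $\Q\oplus B_2\oplus B_3\oplus P_4$. The complex $W$ vanishes in codegrees $0$ and $1$, and in codegrees $3$ and $2$ it is
\[
(\cL_4/P_4)\oplus(B_2\otimes B_3)\oplus\Lambda^3B_2\lra\Lambda^2B_2.
\]
By Lemma \ref{LC}, the first summand maps isomorphically onto the target, and the other two are the differentials of $\cL_5$ and $\cL_4\otimes B_2$. So $C/C'$ is acyclic in codegrees $\leq3$, and $H^i(C'_n)\cong H^i(C_n)$ for $i\geq n-2$. This defines $\rho$ and proves (a) and (b).

The map $\rho$ is natural because $e$ is. The map $\cN(E)\to\cN_v$ induces $\Lambda^\bullet s_v$ on $C$ in the relevant codegrees. By Lemma \ref{LB}, the coefficient of $\pi$ in the image of $\{x\}_m\otimes w$ is $\{\bar x\}_m\otimes\partial_vw$. So $\rho$ commutes with residues.
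\end{proof}

\begin{proof}[Proof of Corollary \ref{homotopy}]
The corresponding sequence of motivic cohomology groups is exact in every degree and weight, by localization and homotopy invariance. In particular $I(k(t))=I(k)$. Theorem \ref{main} presents our complex as the quotient of an exact one by the subcomplex
\[
0\lra I(k)\cdot K^M_{n-2}(k)\lra I(k)\cdot K^M_{n-2}(k(t))\lra\bigoplus_PI(k_P)\cdot K^M_{n-3}(k_P)\lra0.
\]
This subcomplex is exact on the left. If an element $\alpha$ of the middle term has no residues, it comes from $k$. Then $\alpha=\partial_0(\alpha\cdot t)$, which lies in $I(k)\cdot K^M_{n-2}(k)$. So the subcomplex is exact in the middle. The map $K^M_{n-2}(k(t))\to\bigoplus_PK^M_{n-3}(k_P)$ is surjective, so the cokernel on the right is \eqref{defect}. The long exact cohomology sequence finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{recip}]
The sum of the residues of a class in $H^i(k(X),\Q(n))$ is zero, by localization and push-forward along $X\to\operatorname{Spec}k$. Since $\rho$ is surjective and commutes with residues, $\sum\partial_P$ is zero on the cohomology of $\cB_3(k(X),n)$. A map of complexes of vector spaces with this property is null-homotopic.
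\end{proof}

\begin{remark}
Goncharov also defines a quotient of $B_3(F)$ by the relations $\xi(0)=\xi(1)$, where $\xi\in B_3(F(t))$ and $\delta\xi=0$. If $I(\ol F)=0$, then every such $\xi$ is constant by Corollary \ref{homotopy}, and the two groups agree. In that case Conjecture \ref{conj} holds with either definition.
\end{remark}

\section{The rank filtration and the proof of Lemma \ref{LA}}\label{S4}

Let $k_0$ be the prime field of $F$. In this section we work in the $\infty$-category of presheaves of rational complexes on connected smooth affine $k_0$-schemes. All constructions are performed objectwise, and nothing is sheafified. The field $F$ is the filtered union of its smooth $k_0$-subalgebras, so presheaves can be evaluated at $F$. Evaluation commutes with colimits and tensor products, and gives the usual values for $K$, $\cN$ and $\bR$.

Put $\bL_n=(Q\cN)_n$, so that $\pi_{2n-i}\bL_n(F)=V^{n,i}$. We write $\widetilde\bR_m$ for the reduced chains of $B\GL_m$.

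\subsection{Groups of small rank}

Fix $n\geq2$. Call an algebraic group \emph{small} if it is a finite product of groups $\GL_m$ with $m<n$. Let $\Q[H]$ be the linearization of the presheaf represented by $H$. Let $\cD_n$ be the smallest class of presheaves that is closed under shifts and colimits and contains the fibre of $\Q[H]\to\Q$ for every small $H$.

The class $\cD_n$ is stable under tensoring with $\Q[H]$ for small $H$. The presheaf $C_*(BH)$ is the realization of the simplicial object $\Q[H^\bullet]$. Hence $\cD_n$ is stable under tensoring with $C_*(BH)$, and it contains the fibre of $C_*(BH)\to\Q$.

\begin{lemma}\label{orth}
\begin{enumerate}
\item[(a)] $\operatorname{RHom}(X,\bL_n)=0$ for all $X\in\cD_n$.
\item[(b)] For $2\leq m\leq n$ the cone of $\widetilde\bR_m\to\bG_m$ lies in $\cD_n$. In particular, $\bG_m\in\cD_n$ for $2\leq m<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
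(a) Let $H$ be small. By (M3), $\cN(H)$ is the tensor product of $\cN(k_0)$ and a free commutative algebra on generators of weights less than $n$. So $\bL_n(k_0)\to\bL_n(H)$ is an equivalence. By the Yoneda lemma, this is the assertion for the generators of $\cD_n$.

(b) Compute $Q\bR$ by the Harrison complex. The cone of $\bR_m\to\bG_m$ acquires a finite filtration. Its quotients are functorial direct summands of sums of shifts of $\bR_{m_1}\otimes\dots\otimes\bR_{m_r}$, where $r\geq2$, all $m_j>0$ and $\sum m_j=m$. These tensor products are the chains on classifying spaces of small groups. So the map of graded algebras $\bR\to\pi_0\bR=\Q[\sigma]$ induces an equivalence of these cones modulo $\cD_n$. The polynomial algebra $\Q[\sigma]$ has no derived indecomposables in weights $m\geq2$, and the claim follows.
\end{proof}

\subsection{The Euler class}

The functor $Y\mapsto\bigoplus_r\Lambda^rY^\vee[r]$ is symmetric monoidal from the groupoid of free modules under direct sum to that of perfect complexes under tensor product. It therefore induces a map of augmented commutative algebras $\bR\to K\simeq\cN$, which need not preserve weights. On indecomposables it has components
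\[
e_{m,w}\colon\bG_m\lra\bL_w.
\]
The class $\sigma$ goes to zero. By Lemma \ref{orth}, $e_{m,w}=0$ for $w>m$.

Define $e\colon\cG_n(F)\to\cL_n(F)$ as the map induced by $e_{n,n}$. The sum of all the $e_{m,w}$ commutes with cobrackets. For an element of $\cG_n(F)$, take the part of weight $n$ in this identity. No component raises the weight, so only the maps $e_{m,m}$ contribute. Thus $e$ is a map of Lie coalgebras.

If $Y$ has rank $n$, the Chern character of $\sum(-1)^r[\Lambda^rY^\vee]$ is $c_n(Y)$ plus terms of higher weight. So the restriction of $e_{n,n}$ to $\widetilde\bR_n$ is the universal Chern class $c_n\colon\widetilde\bR_n\to\cN_n$, followed by the projection to $\bL_n$. In particular, $e$ is the identity in weight one.

\subsection{Filtration by rank}

We use the direct sum version \cite{AL} of the rank filtration of Rognes \cite{Ro}. Segal's $\Gamma$-space of free modules assigns to a finite set $S$ the groupoid of $S$-graded free modules of finite rank. The modules of total rank $\leq m$ form a $\Gamma$-subspace. Let $\cF_m$ be its rationalized spectrum, and let $\cF_\infty$ be the colimit. There is a map $\cF_\infty\to K$, which is an equivalence on fields.

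The reduced chains of the $m$-th quotient $\Gamma$-space are $S\mapsto(\bR^{\otimes S})_m$. Its spectrum is therefore the part of weight $m$ in the stabilized iterated bar construction of $\bR$, and this construction computes $Q\bR$ \cite{BM}. Hence
\[
\cF_m/\cF_{m-1}\simeq\bG_m,
\]
compatibly with the maps from $\bR_m$.

Tensor product of modules makes $\bT=C_*(B\GL_1)$ an augmented commutative algebra with an algebra map to $K$. Tensoring with a module of rank one preserves the rank. So the $\cF_m$ form a sequence of $\bT$-modules mapping to $K$, with $\cF_1=\bT$. For a $\bT$-module $X$ put
\[
\ol X=X\otimes_{\bT}\Q.
\]
Then $\ol\cF_1=\Q$. The algebra $\bT(F)$ is free on $F^\times$ in homological degree one. Consequently
\[
\ol\cF_\infty(F)\simeq\ol K(F)\simeq\ol M.
\]
Moreover, the passage from $X(F)$ to $\ol X(F)$ preserves connectivity and the lowest homology group. So \eqref{conn} gives, for $n\geq2$,
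\begin{equation}\label{low}
\pi_d(\ol\cF_\infty/\ol\cF_{n-1})(F)=\begin{cases}0,&d<2n-1,\\ \cG_n(F),&d=2n-1.\end{cases}
\end{equation}
Let $q_n\colon\pi_{2n-1}\ol M\to\cG_n(F)$ be the resulting map.

\begin{proof}[Proof of Lemma \ref{LA}(a)]
The presheaf $Q\ol K$ is the cone of $Q\bT\to Q\cN$. The source is built by colimits from tensor powers of $\widetilde\bR_1$, so it lies in $\cD_n$. By Lemma \ref{orth}(a), the projection $Q\cN\to\bL_n$ extends to $Q\ol K$. We obtain a map of presheaves
\[
\ol\cF_\infty/\ol\cF_1\lra\ol K/\Q\lra Q\ol K\lra\bL_n,
\]
which induces $p$ on $H^i(\ol M_n)$ when evaluated at $F$.

The presheaf $\ol\bG_m$ is the realization of $\bG_m\otimes\bT^{\otimes\bullet}$. By Lemma \ref{orth}(b), it lies in $\cD_n$ for $2\leq m<n$. Hence $\ol\cF_{n-1}/\ol\cF_1\in\cD_n$, and our map factors through a map
\[
p'\colon\ol\cF_\infty/\ol\cF_{n-1}\lra\bL_n.
\]
By \eqref{low}, $p$ vanishes in homological degrees below $2n-1$, that is, for $i\geq2$.

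It remains to identify the restriction of $p'$ to $\bG_n$. By Lemma \ref{orth}, a map $\bG_n\to\bL_n$ is determined up to homotopy by its restriction to $\widetilde\bR_n$. For $p'$ this restriction is the universal class $\mathrm{ch}_n$, followed by $\cN_n\to\bL_n$. By Newton's formula,
\[
\mathrm{ch}_n=\frac{(-1)^{n-1}}{(n-1)!}\,c_n+(\text{products of classes of positive weight}),
\]
and the products become zero in $\bL_n$. Therefore
\begin{equation}\label{peq}
p=\frac{(-1)^{n-1}}{(n-1)!}\,e\circ q_n\qquad\text{on }H^1(\ol M_n).
\end{equation}
This proves the assertion for $i=1$.
\end{proof}

\subsection{Weights two and three}

The following argument recovers Suslin's theorem and Theorem B of \cite{KRS1} in the form that we need.

\begin{proof}[Proof of Lemma \ref{LA}(b)]
We have $\pi_d\ol M=\bigoplus_wH^{2w-d}(\ol M_w)$, and $\ol M$ has no decomposable elements in weights $2$ and $3$. So \eqref{slope}, which depends only on part (a), gives
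\[
\pi_3\ol M=\cL_2(F),\qquad\pi_5\ol M=V^{2,-1}\oplus\cL_3(F).
\]
Here $V^{2,-1}$ is the image of $K_5^{(2)}(F)$. The map $q_2$ is an isomorphism by \eqref{low}, so $e$ is an isomorphism in weight two by \eqref{peq}.

In weight three, consider the exact sequence
\[
\pi_5\ol M\stackrel{q_3}{\lra}\cG_3(F)\lra\pi_4\ol\bG_2(F).
\]
Duality acts compatibly on $\bT$ and on the $\cF_m$, and hence on this sequence. It acts by $-1$ on $\cG_3(F)$, by Theorem \ref{KRS}(e), and by $+1$ on $K_5^{(2)}(F)$. So $q_3$ kills $V^{2,-1}$.

We claim that duality acts trivially on $\pi_*\ol\bG_2(F)$. Let $N\subset\GL_2$ be the group of monomial matrices. The groupoid of $S$-graded modules of rank two is the pushout of
\[
S\times B\GL_2\longleftarrow S\times BN\lra(S\times B\GL_1)^2_{h\Sigma_2}.
\]
The last term is homogeneous quadratic in $S$, so its spectrum is zero. Thus $\bG_2$ is the cone of $C_*(BN)\to C_*(B\GL_2)$, compatibly with duality and with the action of $\bT$. It follows that
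\[
\pi_*\ol\bG_2(F)=H_*\bigl(\PGL_2(F),\,N(F)/F^\times\bigr).
\]
On $\PGL_2(F)$ the inverse transpose is conjugation by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in N(F)$. This proves the claim.

So the map $\cG_3(F)\to\pi_4\ol\bG_2(F)$ is zero, and $q_3$ maps $\cL_3(F)$ onto $\cG_3(F)$. By \eqref{peq}, $e\circ q_3$ is multiplication by $2$ on $\cL_3(F)$. Hence $e$ is an isomorphism in weight three.
\end{proof}

\section{Proof of Lemma \ref{LB}}\label{S5}

Let $k\subset E$ be an infinite subfield on which $v$ is trivial. For $x\in k$ the lemma follows from (S2).

Suppose that $\bar x\neq0,1,\infty$. Adjoin independent variables $u_0,\dots,u_m$ to $E$, and extend $v$ by the Gauss valuation, with residue field $\kappa(u_0,\dots,u_m)$. The space $\cL_m(\kappa)$ embeds in $\cL_m(\kappa(u_0,\dots,u_m))$, since by (S2) specialization of the variables gives a retraction. By (S1), it is enough to prove the lemma over the larger field.

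Write $\{x\}_m=-\Cor(y)$, where $y=(1,0,x)$ or $y=(1,0,0,x)$. Relation \eqref{dec} reads
\[
\Cor(y)=\Cor(u)-\sum\pm\Cor\Bigl(0,\frac{u_{i_1}-u_{j_1}}{y_{i_1}-y_{j_1}},\dots,\frac{u_{i_m}-u_{j_m}}{y_{i_m}-y_{j_m}}\Bigr).
\]
The denominators are units, and the pairs $(i_r,j_r)$ are the edges of a tree. So in each term on the right, the residues of the nonzero arguments are algebraically independent over $k$. These arguments therefore generate over $k$ a subfield of the valuation ring. By (S2), $s_v$ acts on the term by reducing its arguments. The result is the right side of the same relation for $\bar y$, which proves the lemma in this case.

Next we recall why the duplication relation
\begin{equation}\label{dup}
\{t^2\}_m=2^{m-1}\bigl(\{t\}_m+\{-t\}_m\bigr)
\end{equation}
holds in $B_m(k_0(t))$, first for $m=2$ and then for $m=3$. The difference of the two sides lies in $\ker\delta$. By \cite{Su} and \cite[Theorem B]{KRS1}, this kernel is a quotient of $H^1(k_0(t),\Q(m))$. By localization and the theorems of Quillen and Borel, that group vanishes unless $m=3$ and $k_0=\Q$, when it has dimension one. In this last case the kernel is spanned by $\{1\}_3$ and is detected by the single-valued trilogarithm, which satisfies \eqref{dup}.

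Now put $c=s_0\{t\}_m\in B_m(k)$, where $s_0$ is the specialization of $k(t)$ at $t=0$. By (S1), $s_v\{x\}_m=c$ for every $x\neq0$ of positive valuation. The same holds for $s_0$ and the elements $t^2$ and $-t$. So \eqref{dup} gives $c=2^mc$, and $c=0$. This settles the case $\bar x=0$. The cases $\bar x=\infty$ and $\bar x=1$ follow from it, using \eqref{three} for $m=3$ and the relations $\{x\}_2=-\{x^{-1}\}_2=-\{1-x\}_2$ for $m=2$. \qed

\section{Correlators of low weight and the proof of Lemma \ref{LC}}\label{S6}

The identities in this section are known for Hodge and motivic correlators \cite{G19,GR}, and the reduction in Lemma \ref{depth} is a form of an argument of Dan \cite{Dan}. We give proofs because we need them in the explicit group $B_3(F)$ and in every characteristic.

The divisors $[x]-[\infty]$, $x\in F$, form a basis of the space of divisors of degree zero on the set $\mathbb P^1(F)$. Using this basis, we regard any function on $F^{n+1}$ as a multilinear form on such divisors. We call the function \emph{projective} if the form is invariant under $\PGL_2(F)$. Put
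\[
[z_0,z_1,z_2,z_3]=\frac{(z_0-z_1)(z_2-z_3)}{(z_0-z_3)(z_2-z_1)}.
\]
For distinct arguments we have $\Cor(x_0,x_1,x_2)=-\{[\infty,x_0,x_1,x_2]\}_2$. The correlator of weight two is projective by the five-term relation.

\subsection{Weight three}

Define $\ell\colon\mathbb P^1(F)^4\to B_3(F)$ as follows. If no two cyclically adjacent points of $z$ coincide, put $\ell(z)=-\{[z_0,z_1,z_2,z_3]\}_3$. If all four points coincide, put $\ell(z)=\{1\}_3$. Otherwise put $\ell(z)=0$. Extend $\ell$ multilinearly to divisors, and for $x\in F^4$ set
\begin{equation}\label{psi}
\psi(x)=\ell([x_0]-[\infty],\dots,[x_3]-[\infty])=\ell(x)-\sum_{j=0}^3\ell(x|_{x_j=\infty})-\{1\}_3.
\end{equation}
The function $\psi$ is projective and cyclically symmetric.

\begin{lemma}\label{wt3}
For all $x\in F^4$ one has $\Cor(x)=\psi(x)$. In particular, $\Cor(0,x,1,y)=\{x,y\}_{2,1}$ for $x,y\neq0,1$.
\end{lemma}

\begin{proof}
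Put $\epsilon=\Cor-\psi$. By \eqref{three} and \eqref{rep}, $\epsilon$ vanishes on tuples with a repeated entry. For distinct arguments, the five-term relation gives
\[
\delta\psi(x)=\sum_j\bigl(\Cor(\hat x_j)-\Cor(\hat x_{j+1})\bigr)\otimes(x_{j+1}-x_j)=D(x),
\]
where $\hat x_j$ is the tuple with $x_j$ omitted. So $\delta\epsilon=0$ on all tuples.

Let $a,b,w,w'\in F$ be distinct. The map $g(r)=(a-r)/(b-r)$ sends $a,b,\infty$ to $0,\infty,1$. Put $z=g(w)$ and $z'=g(w')$. Since $\psi$ is projective,
\[
\psi(a,w,w,w')-\psi(b,w,w,w')=\psi(0,\omega),
\]
where $\omega=([z]-[1])\otimes([z]-[1])\otimes([z']-[1])$ is a combination of words in the letters $1,z,z'$. The left side is unchanged if $\psi$ is replaced by $\Cor$. By \eqref{dec}, it therefore equals $\Cor(0,\omega')$ for a universal combination $\omega'$ of words in the same letters. Hence $\delta\Cor(0,\omega-\omega')=0$.

Apply this in the generic case, using an affine map to replace $0,1,z,z'$ by independent variables $u_0,\dots,u_3$. The valuations along $u_0=u_i$ map the multiplicative group to a vector space with basis $f_1,f_2,f_3$. Under this map, the iterated cobracket of $\Cor(u_0,u_i,u_j,u_l)$ becomes
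\[
(f_i\wedge f_j)\otimes f_l-(f_j\wedge f_l)\otimes f_i,
\]
by \eqref{cob} and \eqref{rep}. This map on words is dual to the triple commutator $[[\,\cdot\,,\cdot\,],\cdot\,]$, so its kernel is spanned by shuffle products. Thus $\omega-\omega'$ is a combination of shuffle products.

It follows that $\epsilon(0,\omega)=0$ over every field. Only two words in $\omega$ have no repeated letter, so $\epsilon(0,1,z,z')=-\epsilon(0,z,1,z')$. By affine invariance and cyclic symmetry, $\epsilon$ is alternating. A cycle of length four is an odd permutation, so $\epsilon=0$.
\end{proof}

\subsection{Repeated arguments}

Each factor in \eqref{cob} is the correlator of an arc of the cyclic word $x$. Each arc occurs twice, once as the left factor and once as the right factor. Its two partners consist of the remaining letters together with one or the other end of the arc. This has the following consequence.
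\begin{enumerate}
\item[$(*)$] If all letters of an arc are equal, then the two terms containing it cancel, whatever value is assigned to that arc.
\end{enumerate}

\begin{lemma}\label{limit}
For every $x\in F^5$ one has $D(x)\in\delta\cL_4(F)$, and $D$ satisfies the shuffle relations on $F^5$. For every $x\in F^6$, the component of $D(x)$ in $B_2\otimes B_3$ lies in the image of $\cL_5(F)$.
\end{lemma}

\begin{proof}
We may assume that $x$ is not constant. Choose a tuple $u$ with distinct entries in $F$, so that $x+tu$ has distinct entries in $F(t)$. Let $s\colon\cL(F(t))\to\cL(F)$ be the specialization at $t=0$, followed by the projection that kills $\pi=t$. It is a map of Lie coalgebras. Put $\xi=s(e\Cor(x+tu))$. Then $\delta\xi$ is obtained by applying $s\circ e$ to $D(x+tu)$.

Let $y$ be a nonconstant arc of $x$ with at most four letters, and let $y(t)$ be the corresponding arc of $x+tu$. We claim that $s\Cor(y(t))=\Cor(y)$. In weights one and two this is immediate from Lemma \ref{LB}. In weight three it holds term by term in \eqref{psi}, unless three letters of $y$ coincide, say $y_0=y_1=y_2$. In that case $\ell(y(t))$ and $\ell(y(t)|_{y_3=\infty})$ have the same specialization and cancel. The other terms add up to $\{1\}_3-\{1\}_3=0$, as required.

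The constant arcs contribute nothing, by $(*)$. So $\delta\xi$ and $D(x)$ agree in all components whose two factors have weight at most three. The shuffle relations for $D(x)$ follow by specializing those for $D(x+tu)=\delta\Cor(x+tu)$.
\end{proof}

Substituting \eqref{rep} and Lemma \ref{wt3} into \eqref{cob}, and using \eqref{three}, we find for $x,y\neq0,1$ that
\begin{equation}\label{values}
\begin{aligned}
D(0,0,x,1,y)&=\gamma(x,y),\\
D(0,0,0,1,y)&=\{y\}_3\otimes y,\\
D(0,0,x,1,1)&=\{x\}_3\otimes x-\{1-x\}_3\otimes(1-x)-\{1-x^{-1}\}_3\otimes(1-x^{-1}).
\end{aligned}
\end{equation}
The second formula also holds for $y=1$. In the same way, the component of $D(0,0,0,x,1,y)$ in $B_2\otimes B_3$ is
\begin{equation}\label{wt5}
-\{x\}_2\otimes\{y\}_3-\{y\}_2\otimes\{x\}_3.
\end{equation}

\subsection{Weight four}

\begin{lemma}\label{proj}
The function $D$ on $F^5$ is projective.
\end{lemma}

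\begin{proof}
For a base point $b\in\mathbb P^1(F)$ and a divisor $Z$ of degree zero, put
\[
\Delta_bZ=\sum_aZ(a)\,([a]-[b])\otimes([a]-[b]).
\]
The form $D(Z_0,\dots,Z_4)$ is given by \eqref{cob}, with the two copies of $x_j$ replaced by the two tensor factors of $\Delta_\infty Z_j$. We have $\Delta_bZ-\Delta_\infty Z=Z\otimes Y+Y\otimes Z$, where $Y=[\infty]-[b]$. So replacing $\Delta_\infty$ by $\Delta_b$ adds the sum
\[
\sum\bigl(\Cor(A)\wedge\Cor(Y,A')+\Cor(Y,A')\wedge\Cor(A)\bigr)=0.
\]
Here $A$ runs over the arcs of $(Z_0,\dots,Z_4)$ with $2$, $3$ or $4$ letters, and $A'$ is the complementary arc. Thus the formula does not depend on the base point. Only the cyclic symmetry of the forms $\Cor$ was used.

The correlators of weights two and three are projective. In weight one,
\[
\Cor(Z,Z')=\prod_{a\neq b}\det(\tilde a,\tilde b)^{Z(a)Z'(b)},
\]
where $\tilde a=(a,1)$ and $\widetilde\infty=(1,0)$. A projective transformation rescales these vectors and the determinant. Since $Z$ and $Z'$ have degree zero, it changes the form by diagonal forms $\lambda_c^{Z(c)Z'(c)}$, with $c\in\mathbb P^1(F)$ and $\lambda_c\in F^\times$. To compute the contribution of one diagonal form to $D$, choose a base point $b\neq c$. In the basis $[a]-[b]$, the form is supported on the arc $(c,c)$. So its contribution vanishes by $(*)$.
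\end{proof}

\begin{lemma}\label{depth}
For every $x\in F^5$ one has $D(x)\in U$.
\end{lemma}

\begin{proof}
We work modulo $U$. Suppose first that $x$ has a repeated entry, and translate an entry of largest multiplicity to $0$. Below, $a,b,c$ are nonzero.

If the zeros are cyclically consecutive, then $D(x)\equiv0$. For two or three zeros this follows from \eqref{values} by affine invariance and cyclic symmetry. For more zeros it follows from a shuffle relation. To treat the other cases, use the shuffle relations that insert a zero into the words $(0,0,a,b)$ and $(0,a,b,c)$:
\begin{gather*}
3D(0,0,0,a,b)+D(0,0,a,0,b)=0,\\
2D(0,0,a,b,c)+D(0,a,0,b,c)+D(0,c,0,a,b)=0.
\end{gather*}
The first gives $D(0,0,a,0,b)\equiv0$. By the second, $D(0,a,0,b,c)$ changes sign under a cyclic permutation of $a,b,c$. This permutation has order three, so $D(0,a,0,b,c)\equiv0$.

It follows that $D(Z_0,\dots,Z_4)\equiv0$ whenever the divisors $Z_j$ are supported on a common set of five points. Indeed, by Lemma \ref{proj} we may assume that one of the points is $\infty$, and five letters chosen from the other four points contain a repetition.

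Now take a tuple $x$ with $x_i=x_j$ for some $i\neq j$, and take any $b\in F$. Apply the last statement to the divisors $[x_r]-[b]$, and expand in the standard basis. Dropping the tuples that visibly have a repetition, we obtain
\[
D(x|_{x_i=b})+D(x|_{x_j=b})\equiv0.
\]
So $D$ is alternating modulo $U$. The signs of the six $(2,2)$-shuffles add up to $2$. The corresponding shuffle relation therefore gives $2D\equiv0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LC}]
By Lemma \ref{limit} and \eqref{values}, the space $\delta\cL_4(F)$ contains $U$. Hence $\cL_4(F)\to\Lambda^2B_2$ is surjective and $U_0\subset\delta(P_4)$. The image of $\cL_5(F)$ in $B_2\otimes B_3$ contains the elements \eqref{wt5}. Adding these elements for $(x,y)$ and $(x,y^{-1})$ gives $-2\{x\}_2\otimes\{y\}_3$, so this map is surjective too.

Finally, the elements of $P_4$ are cocycles in $\ol M$, so $P_4\subset e(\cG_4(F))$ by Lemma \ref{LA}(a). By Theorem \ref{KRS}(a),(c) and Lemma \ref{depth}, we have $\delta\cG_4(F)\subset U$. Therefore
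\[
\delta(P_4)\subset U\cap(B_3\otimes F^\times)=U_0,
\]
by Theorem \ref{Gangl}.
\end{proof}

\end{document}
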